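\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,width=16cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\GL}{\mathrm{GL}}

\title[Periodic points over non-archimedean fields]{Periodic points of endomorphisms of projective spaces\\ over non-archimedean fields}
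\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{equidistribution, periodic point, Berkovich space, canonical measure}

\begin{document}

\begin{abstract}
We prove that for an endomorphism $f$ of degree $d\ge 2$ of $\P^k$ over an algebraically closed complete non-archimedean field of characteristic $0$, the fixed points of $f^n$ equidistribute towards the canonical measure of $f$ on the Berkovich space. There is no condition on the dimension, on the reduction or the coefficients of $f$, or on the residue characteristic.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field which is complete for a non-archimedean absolute value, possibly the trivial one. Let $f:\P^k\to\P^k$, $k\ge1$, be an endomorphism of algebraic degree $d\ge2$ defined over $K$. It acts on the Berkovich space $\P^{k,\an}$, a compact space containing $\P^k(K)$ \cite{Ber}. If $\zeta$ is the Gauss point, the measures $d^{-kn}(f^n)^*\delta_\zeta$ converge to a probability measure $\mu_f$, the canonical measure of Chambert-Loir \cite{CL}. The map $f^n$ has $1+d^n+\cdots+d^{kn}$ fixed points counted with multiplicity. We write $\nu_n^f$ for the probability measure giving the same weight to each of them.
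\medskip

Our purpose is to determine the limit of these measures in every dimension.

\begin{theorem}\label{thm:main}
Let $K$ be an algebraically closed complete non-archimedean field of characteristic $0$ and $f$ an endomorphism of $\P^k$ over $K$ of algebraic degree $d\ge2$. Then
\[
\nu_n^f\to\mu_f
\]
weakly on $\P^{k,\an}$. Moreover, for every $\eta>0$,
\[
\nu_n^f\big\{a:\ |\det(I-Df^n(a))|<\exp(-\eta d^n)\big\}\to0 .
\]
\end{theorem}

Over $\C$, the equidistribution of periodic points is due to Lyubich \cite{Lyu} for $k=1$ and to Briend--Duval \cite{BD} in general. See \cite{DDK} for its speed, and \cite{LZ1}, \cite{LZ2} for automorphisms and meromorphic maps of compact K\"ahler manifolds.
\smallskip

Over non-archimedean fields, Favre and Rivera-Letelier settled the case of the line.

\begin{theorem}[\cite{FRL10}]\label{thm:FRL}
Let $K$ be of characteristic $0$ and $f$ a rational function over $K$ of degree at least $2$. Then $\nu^f_n\to\mu_f$ on $\P^{1,\an}$.
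\end{theorem}

Its proof uses potential theory on a tree. See \cite{FRL25}, \cite{Bot} for repelling points on the line, and \cite{Gig} for preimages of points in higher dimension.

For $k\ge2$, the known route to periodic points is arithmetic. Suppose that $f$ is defined over a number field, or over the function field of a curve, and that the absolute value comes from a place of this field. Then the convergence of $\nu_n^f$ follows by combining \cite{BD} with the equidistribution of small points \cite{Yuan}, \cite{Fab}, \cite{Gub}. See \cite{Yap} for rates, and \cite{YZ}, \cite{GSYY} for small points over finitely generated fields. A small height is not enough at an arbitrary absolute value, as Remark \ref{rem:height} shows. To our knowledge, Theorem \ref{thm:main} was open for every $k\ge 2$, even for $K=\C_p$.
\medskip

Our starting point is the method used by Ahn \cite{Ahn} for inverse images of currents on compact K\"ahler manifolds, which goes back to Forn\ae ss--Sibony \cite{FS} and Dinh--Sibony \cite{DS09}, \cite{DS10}. One regularizes at a scale $r$. This costs only $\log(1/r)$, and the gap between the dynamical degrees divides the cost by $d^n$. So $r$ may be doubly exponentially small. The error of regularization is controlled by a \L ojasiewicz inequality away from the critical values, with an exponent given by the cocycle of local multiplicities, and the remaining region carries little mass. We follow this scheme. We replace the equation $F^n(y)=y$, where $F$ lifts $f$, by $F^n(y)=y+t$ with $t$ generic of size $r=\exp(-\eta d^n)$, and we move the solutions back to $t=0$.
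\smallskip

There are three obstacles. First, the solutions degenerate where $J_n:=\det(I-DF^n)$ vanishes, and $J_n$ is not a cocycle. Second, the expansion on which the complex proofs rely may be absent: if $f$ has good reduction, no multiplier has absolute value greater than $1$. Third, the coefficients of $f$ may be extremely close to algebraic numbers, so no Liouville inequality bounds $J_n$ from below.
\smallskip

We replace the multiplicity cocycle by the cocycle $DF^n$ itself. It preserves a smallest algebraic bundle of frames, up to a constant matrix. On this bundle, a dimension count produces a polynomial of degree $o(d^n)$ which lies, with controlled coefficients, in the ideal generated by $J_n$ and $F^n(y)-y$. Such a polynomial can be very small only at few solutions. To prove that it is not zero, we use a single complex repelling cycle and a lower bound for $|\alpha^n-1|$.

The bundle of frames is a form of the algebraic hull of a cocycle \cite{Zim} and of Malgrange's Galois groupoid (see \cite{Cas}), and its construction is close to that of orbit closures in \cite{AC}. The auxiliary polynomial is in the tradition of Siegel and Stepanov \cite{Ste}. For ultrapowers of valued fields in dynamics, see \cite{FG}.
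\medskip

Multiplicities and exact periods play no role in the limit.

\begin{corollary}\label{cor:main}
Let $K$ and $f$ be as in Theorem \ref{thm:main}. The set of simple fixed points of $f^n$ with exact period $n$ has $(1+o(1))d^{kn}$ elements and equidistributes towards $\mu_f$. In particular, the support of $\mu_f$ lies in the closure in $\P^{k,\an}$ of the periodic points of $\P^k(K)$.
\end{corollary}

The hypothesis on the characteristic cannot be dropped, see Section \ref{sec:last}. Our proof gives no speed of convergence, and it uses the affine cone over $\P^k$.

\begin{question}
Is the convergence in Theorem \ref{thm:main} exponentially fast? Does it hold for polarized endomorphisms of all projective varieties?
\end{question}

\noindent\textbf{Notation.} From now on $K$ has characteristic $0$, except in Remark \ref{rem:charp}. We put $N:=k+1$. Vectors and matrices carry the maximum norm, and $B$ is the closed unit polydisc of $\A^N$. The Gauss norm $\|s\|$ of a polynomial $s$ is the largest absolute value of its coefficients. A point of a $K$-variety with values in an extension of $K$ is \emph{generic} if it lies on no proper subvariety defined over $K$. Solutions of equations are counted with multiplicity. The letter $C$ denotes constants independent of $n$.

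\section{Preliminaries}

\subsection{Homogeneous lifts}\label{sec:lift}
Let $K_1$ be a complete algebraically closed extension of $K$. The projection between the Berkovich spaces over $K_1$ and $K$ is continuous, and it respects the measures $\nu_n^f$ and $(f^n)^*\delta_\zeta$. So we may assume that $|K^*|=\R_{>0}$.

Let $K'$ be a complete algebraically closed extension of $K$. We call $\xi\in B(K')$ a \emph{Gauss lift} if $|s(\xi)|=\|s\|$ for all $s\in K[y]$, where $y=(y_1,\dots,y_N)$. A Gauss lift is generic, and every point at distance less than $1$ from it is again a Gauss lift. We fix $K'$ and a Gauss lift $\xi$. The field $K'$ will be enlarged once, in Section \ref{sec:cocycle}. A point $y\in B(K')$ defines a point of the compact space $B^\an$, hence a Dirac mass $\delta_y$ on it.

Let $F:\A^N\to\A^N$ be a homogeneous lift of $f$. By the Nullstellensatz, we can scale $F$ so that
\[
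2|y|^d\le|F(y)|\le M|y|^d\quad\text{on }K'^N,
\]
where $M\ge2$ bounds the coefficients of $F$. Then $F$ is $M$-Lipschitz on $B(K')$. If $F^n(y)\in B$, the points $y,\dots,F^{n-1}(y)$ are in $B$ as well. If $n\ge1$ and $F^n(y)=uy+t$ with $|u|\le1$, then
\begin{equation}\label{eq:size}
|y|<1\ \text{ when }|t|\le1,\qquad |y|\le|t|^{1/d^n}\ \text{ when }|t|\ge1 .
\end{equation}
We define
\[
G_n(y):=F^n(y)-y,\qquad J_n(y):=\det(I-DF^n(y)),
\]
\[
\mu_n:=d^{-Nn}\sum_{F^n(y)=\xi}\delta_y,\qquad \nu_n:=d^{-Nn}\sum_{G_n(y)=0}\delta_y .
\]

\begin{lemma}\label{lem:cone}
Suppose that $\mu_n$ converges weakly on $B^\an$, that $\nu_n-\mu_n\to0$, and that for every $\eta>0$ we have $\nu_n\{|J_n|<\exp(-\eta d^n)\}\to0$. Then Theorem \ref{thm:main} holds.
\end{lemma}

\begin{proof}
The origin is a simple zero of $G_n$. Apart from this atom, $\mu_n$ and $\nu_n$ are carried by the compact set $\{M^{-1}\le|y|\le1\}$, on which the projection to $\P^{k,\an}$ is continuous. It sends $\mu_n$ to $d^{-kn}(f^n)^*\delta_\zeta$. The scheme $\{G_n=0\}\setminus\{0\}$ is an \'etale cover of degree $d^n-1$ of the fixed point scheme of $f^n$. So the projection sends $\nu_n$, without its atom at $0$, to $(1-d^{-Nn})\nu_n^f$. Finally, if $y\ne0$ is a zero of $G_n$ above $a\in\P^k$, Euler's relation gives $J_n(y)=(1-d^n)\det(I-Df^n(a))$, and $|1-d^n|\le1$.
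\end{proof}

\subsection{Test functions}
A \emph{test function} is a function $\varphi=\log\max_i|s_i|$ on $B^\an$, where the $s_i\in K[y]$ are finitely many polynomials and one of them is a non-zero constant. We put $\deg\varphi:=\max_i\deg s_i$. Sums and maxima of test functions are test functions. So their $\Q$-linear span is a lattice, which contains the constants and separates points. By the Stone--Weierstrass theorem it is dense in $C^0(B^\an)$. For each test function $\varphi$ there is $\rho>0$ such that $\varphi(y)=\varphi(y')$ for all $y,y'\in B(K')$ with $|y-y'|<\rho$.

\subsection{Moderate sequences}\label{sec:moderate}
A bounded real sequence tends to $0$ if it does so along every non-principal ultrafilter. We fix such an ultrafilter $\Uc$ on the integers. From Section \ref{sec:cocycle} on, limits are taken along $\Uc$, and statements about $n$ are meant for $\Uc$-almost all $n$.

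A sequence $(c_n)$ in $K'$ is \emph{moderate} if $|c_n|\le C^n$ for some $C$. Moderate sequences, modulo equality almost everywhere, form a valuation ring $\Oc$ of the ultrapower of $K'$. Its units are the sequences with $C^{-n}\le|c_n|\le C^n$ for some $C$. Its residue field $\Omega$ is algebraically closed and contains $K'$. A sequence $v_n$ in a fixed finite-dimensional vector space is moderate if its coordinates are, and we denote its reduction by $\bar v$. Thus $\bar v\ne0$ if and only if $|v_n|\ge C^{-n}$ for some $C$.

\begin{lemma}\label{lem:alpha}
If $\alpha\in K^*$ is not a root of unity, then $(\alpha^n-1)$ is a unit of $\Oc$.
\end{lemma}

\begin{proof}
The sequence is moderate, and $|\alpha^n-1|\ge1$ if $|\alpha|\ne1$. Let $|\alpha|=1$. There is $\rho>0$ such that $|\beta^n-1|=|n|\,|\beta-1|$ for all $n$ when $|\beta-1|<\rho$. If no positive power of $\alpha$ is within $\rho$ of $1$, we are done. Otherwise let $\beta\neq1$ be such a power. Then $|\alpha^n-1|\ge|\beta^n-1|=|n|\,|\beta-1|$. In characteristic $0$ we have $|n|\ge n^{-C}$.
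\end{proof}

\section{Regularization of the periodic points}\label{sec:reg}

For $0<r\le1$, choose $c_r\in K$ with $|c_r|=r$ and $c_1=1$. Put $t_r:=c_r\xi$ and
\[
\nu_{n,r}:=d^{-Nn}\sum_{G_n(y)=t_r}\delta_y .
\]
The next proposition takes the place of the logarithmic estimate for super-potentials used in \cite{DS09} and \cite{Ahn}.

\begin{proposition}\label{prop:log}
Let $c_0:=2\log(2M)$. For every non-zero $s\in K[y]$ and every $n\ge1$,
\begin{gather}
0\le\langle\mu_n-\mu_{n+1},\log|s|\rangle\le \tfrac12c_0d^{-n}\deg s,\label{eq:cauchy}\\
\log\|s\|-c_0\deg s\le\langle\mu_n,\log|s|\rangle\le\log\|s\|,\label{eq:mu}\\
0\le\langle\mu_n-\nu_{n,r},\log|s|\rangle\le d^{-n}\deg s\cdot\log(1/r).\label{eq:nu}
\end{gather}
\end{proposition}

\begin{proof}
We use the fact that a polynomial without zeros on a closed polydisc of $K'^N$ has constant absolute value there.

Let $y\in F^{-1}(\xi)$ and $|w|\le1/(2M)$. Then $|F(y+w)-\xi|<1$, so $F(y+w)$ is generic. Hence $y+w$ is generic and $s(y+w)\ne0$. Therefore $|s(y)|$ is the supremum of $|s|$ on the polydisc of center $y$ and radius $1/(2M)$. This gives
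\begin{equation}\label{eq:first}
\log\|s\|-\tfrac12c_0\deg s\le\langle\mu_1,\log|s|\rangle\le\log\|s\| .
\end{equation}

The map $(y,u)\mapsto(F^n(y)-uy,u)$ is finite and flat of degree $d^{Nn}$. So the norm
\[
s_n(t,u):=\prod_{F^n(y)=uy+t}s(y)
\]
is a polynomial over $K$. By \eqref{eq:size}, the degrees of $s_n(\cdot,0)$ and $s_n(\cdot,1)$ are at most $d^{(N-1)n}\deg s$. We have
\[
d^{Nn}\langle\mu_n,\log|s|\rangle=\log\|s_n(\cdot,0)\|,\qquad d^{Nn}\langle\mu_{n+1},\log|s|\rangle=\langle\mu_1,\log|s_n(\cdot,0)|\rangle .
\]
So \eqref{eq:first} for $s_n(\cdot,0)$ gives \eqref{eq:cauchy}. We obtain \eqref{eq:mu} by summation.

Let $u\in K'$ with $|u|\le1$, and let $F^n(y)=uy+\xi$. Then $|y|<1$ by \eqref{eq:size}, so $F^n(y)$ is a Gauss lift and $s(y)\ne0$. Thus $s_n(\xi,\cdot)$ has no zero in the closed unit disc, and $\|s_n(\cdot,1)\|=\|s_n(\cdot,0)\|$. Finally, every $T\in K[t]$ satisfies $r^{\deg T}\|T\|\le|T(t_r)|\le\|T\|$. For $T=s_n(\cdot,1)$ this is \eqref{eq:nu}.
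\end{proof}

\begin{corollary}\label{cor:test}
The sequence $\mu_n$ converges weakly. For every test function $\varphi$,
\[
|\langle\mu_n-\nu_{n,r},\varphi\rangle|\le d^{-n}\deg\varphi\cdot\log(1/r).
\]
\end{corollary}

\begin{proof}
Let $\varphi=\log\max|s_i|$. The residue field of $K$ is infinite. So there is a combination $s=\sum w_is_i$, with $w_i\in K$ and $|w_i|\le1$, such that $\log|s|=\varphi$ on the finite supports of $\mu_n$, $\mu_{n+1}$ and $\nu_{n,r}$. Hence \eqref{eq:cauchy} and \eqref{eq:nu} hold for $\varphi$.
\end{proof}

\section{The derivative cocycle}\label{sec:cocycle}

\subsection{An invariant bundle of frames}
Let $\Xc:=\A^N\times\GL_N$, with $\GL_N$ acting on the right of the second factor. The rational map
\[
\widehat F(y,p):=(F(y),DF(y)p)
\]
commutes with this action and has degree $d^N$. Let $z=(y,p)$ be such that $F^{-j}(F^j(y))$ contains no critical point of $F^j$. We write $[z]_j:=\widehat F^{-j}(\widehat F^j(z))$, that is,
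\[
[z]_j=\big\{\big(y',DF^j(y')^{-1}DF^j(y)p\big):\ F^j(y')=F^j(y)\big\}.
\]

\begin{proposition}\label{prop:bundle}
There are a closed subgroup $H\subset\GL_N$, a matrix $\lambda\in\GL_N(K)$ normalizing $H$, a non-empty Zariski open set $U\subset\A^N$ and an irreducible closed subvariety $P\subset U\times\GL_N$, all defined over $K$, with the following properties.
\begin{enumerate}
\item For $y\in U$, the fibre $P_y$ is a coset $pH$.
\item If $y$ and $F^j(y)$ are in $U$ and $DF^j(y)$ is invertible, then $DF^j(y)P_y=P_{F^j(y)}\lambda^j$.
\item If $z=(y,p)$ is a point of $P$ over an algebraically closed extension of $K$ and $y$ is generic, then $\bigcup_j[z]_j$ is Zariski dense in $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L_j:=(\widehat F^j)^*K(\Xc)$ and $\F:=\bigcap_jL_j$. Then $\widehat F^*$ is an automorphism of $\F$. The algebraic closure $\F'$ of $\F$ in $K(\Xc)$ is finite over $\F$. We have $\widehat F^*\F'\subset\F'$, and these two fields have the same degree over $\F$, so they are equal. Hence $\F'\subset L_j$ for all $j$, and $\F'=\F$.

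Let $g$ be a matrix of independent variables. For $u\in\F$, the function $u(zg)$ belongs to $\bigcap_jL_j(g)=\F(g)$. So $\GL_N$ acts rationally on a model $W$ of $\F$. By Weil's regularization theorem \cite{Weil}, we can choose $W$ so that the action is regular. An invariant element of $\F$ is a rational function of $y$ which factors through $F^j$ for every $j$. If it were not constant, its degree would be at least $d^j$ for every $j$. So the invariants are constant, and $W$ has a dense orbit by Rosenlicht's theorem \cite{Ros}. We may take $W=H\backslash\GL_N$ for a closed subgroup $H$.

We obtain an equivariant rational map $\pi:\Xc\dashrightarrow H\backslash\GL_N$. Its domain of definition is invariant, so it is of the form $U\times\GL_N$. Let $P$ be the fibre of $\pi$ over the class $H$. Then (1) holds. All fibres of $\pi$ are translates of $P$, and the generic one is geometrically irreducible because $\F'=\F$. So $P$ is irreducible. The automorphism $\widehat F^*$ of $\F$ defines an equivariant automorphism of $H\backslash\GL_N$. It is of the form $Hg\mapsto H\lambda g$ with $\lambda$ normalizing $H$. This gives (2).

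For (3), we work over an algebraically closed field $\Omega_0$ of infinite transcendence degree over $K$. Let first $z\in\Xc(\Omega_0)$ be generic, and identify $K(\Xc)$ with $K(z)$. Let $Z$ be the Zariski closure of the increasing union $\bigcup_i[z]_i$. For each $j$, this union is stable under the automorphisms of $\Omega_0$ fixing $L_j=K(\widehat F^j(z))$. So the smallest field of definition of $Z$ is contained in every $L_j$, hence in $\F$. As $Z$ contains $z$, it contains the locus of $z$ over $\F$, which is the fibre of $\pi$ through $z$. Since $\pi$ is constant on each $[z]_i$, the set $Z$ is this fibre. Now a point $(y,p)$ with $y$ generic is a right translate of a generic point of $\Xc$, and the construction commutes with right translations.
\end{proof}

Let $\overline P$ be the closure of $P$ in the product of $\A^N$ with the space of $N\times N$ matrices. Let $\Ac$ be its coordinate ring, an integral domain. By (2), the polynomial map
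\[
\Phi(y,p):=(F(y),DF(y)p\lambda^{-1})
\]
sends $\overline P$ into itself, and $\Phi^m(y,p)=(F^m(y),DF^m(y)p\lambda^{-m})$. We enlarge $K'$ so that $P(K')$ contains a generic point $\hat\xi=(\xi,p_0)$ above $\xi$. This is possible because the Gauss norm extends from $K(y)$ to the field $K(P)$.

\begin{lemma}\label{lem:dense}
Let $\Tc\subset\Ac$ be a finite-dimensional subspace and $b\in K[y]$ a non-zero polynomial. There are an integer $j$ and a non-zero $b_1\in K[y]$ such that, for every $z=(y,p)\in\overline P(\Omega)$ with $b_1(y)\det p\ne0$:
\begin{enumerate}
\item $b(y')\det DF^j(y')\ne0$ for all $y'\in F^{-j}(F^j(y))$;
\item $[z]_j\subset P$, and no non-zero element of $\Tc\otimes\Omega$ vanishes on $[z]_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may enlarge $\Tc$ to the space of all polynomials up to some degree, which is stable under $H$. For $y\in U$, the two conditions then do not depend on $p\in P_y$. They define a constructible subset of $U$ over $K$. By Proposition \ref{prop:bundle}, it contains the generic point when $j$ is large. So it contains a set $\{b_1\neq0\}$. It remains to note that $\overline P\cap(U\times\GL_N)=P$.
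\end{proof}

\subsection{The eigenvalue $1$}
Let $\Gamma$ be the Zariski closure of the group generated by $H$ and $\lambda$. Then $H$ is normal in $\Gamma$ and $\Gamma/H$ is commutative. A superscript $0$ denotes the identity component. For the standard facts on tori used below, see \cite{Bor}.

\begin{lemma}\label{lem:group}
Let $g\in\Gamma(\Omega)$. Suppose that $h\mapsto\det(I-hg)$ vanishes identically on a connected component of $H$. Then $\Gamma$ has a character $\chi$, trivial on $H$, such that $\chi(g)=1$ and such that, for every $u\in\Gamma$, the value $\chi(u)$ is a non-empty product of eigenvalues of $u$, with repetitions allowed.
\end{lemma}

\begin{proof}
We work over $\Omega$. There is $w\in Hg$ with $\det(I-hw)=0$ for all $h\in H^0$. Let $T$ be a maximal torus of $H^0$. Since maximal tori are conjugate, we can multiply $w$ on the left by an element of $H^0$ so that it normalizes $T$. Then $w$ permutes the weight spaces of $T$ in $\Omega^N$.

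As $T$ is irreducible, there is a cycle $V_1,\dots,V_c$ of weight spaces such that the determinant of $I-tw$ on $\bigoplus V_i$ vanishes for all $t\in T$. This determinant is equal to
\[
\det\big(I-\sigma(t)\,w^c|_{V_1}\big),
\]
where $\sigma$ is the product of the $c$ weights. It is a polynomial in $\sigma(t)$ with constant term $1$. So $\sigma$ is the trivial character, and $w^c$ has the eigenvalue $1$ on $V_1$. By conjugation, it has the eigenvalue $1$ on each $V_i$.

Let $Z$ be the identity component of the centralizer of $T$ in $\Gamma$. It has finite index in the normalizer of $T$. Choose a positive multiple $\ell$ of $c\,[\Gamma:\Gamma^0]$ with $w^\ell\in Z$. The semisimple part $s$ of $w^\ell$ lies in a maximal torus $\widetilde T$ of $Z$. This torus contains $T$ and is maximal in $\Gamma^0$. It preserves each $V_i$, and on $V_i$ it has a weight which takes the value $1$ at $s$. Let $\widetilde\sigma$ be the product of these $c$ weights. Then $\widetilde\sigma(s)=1$, and $\widetilde\sigma$ is trivial on $T=(\widetilde T\cap H)^0$. So a positive power $\widetilde\sigma^{a}$ is trivial on $\widetilde T\cap H$.

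The group $\Gamma^0/(\Gamma^0\cap H)$ is connected and commutative. The image of $\widetilde T$ is its maximal torus, hence a direct factor. So $\widetilde\sigma^a$ extends to a character $\chi_0$ of $\Gamma^0$ which is trivial on $\Gamma^0\cap H$. We have $\chi_0(w^\ell)=\chi_0(s)=1$. The semisimple part of any $u\in\Gamma^0$ is conjugate to an element of $\widetilde T$, so $\chi_0(u)$ is a product of $ac$ eigenvalues of $u$. Since $\Gamma/H$ is commutative, $\chi(u):=\chi_0(u^\ell)$ is a character of $\Gamma$ which is trivial on $H$. It has the required properties.
\end{proof}

\begin{proposition}\label{prop:nonzero}
Let $g\in\Gamma(\Omega)$ be the reduction of the sequence $(\lambda^n)$. Then $h\mapsto\det(I-hg)$ vanishes identically on no component of $H$.
\end{proposition}

\begin{proof}
The map $F$ and the set $U$ are defined over a finitely generated subfield $K_0$ of $K$. Embed its algebraic closure in $\C$. The map $F$ extends to an endomorphism of $\P^N(\C)$ of degree $d$. By \cite{BD}, its repelling periodic points equidistribute towards the equilibrium measure, which gives no mass to proper algebraic subsets. So they are Zariski dense, and one of them lies in $U$. Call it $y_0$, and let $j$ be its period. It is algebraic over $K_0$, so it is a point of $U(K)$. All eigenvalues of $DF^j(y_0)$ have complex modulus greater than $1$. Hence no non-empty product of them is a root of unity.

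For $p\in P_{y_0}$, Proposition \ref{prop:bundle} gives $\Lambda:=p^{-1}DF^j(y_0)p\in H\lambda^j$. Suppose that the statement fails, and let $\chi$ be given by Lemma \ref{lem:group}. Like every character of $\Gamma$, it is defined over the algebraically closed field $K$. Put $\alpha:=\chi(\lambda)\in K^*$. Then $\alpha^j=\chi(\Lambda)$, so $\alpha$ is not a root of unity. But the reduction of $(\alpha^n)$ is $\chi(g)=1$. This contradicts Lemma \ref{lem:alpha}.
\end{proof}

\section{Continuation of solutions}

Where $J_n$ is not too small, a \L ojasiewicz inequality with exponent $1/2$ holds at the scale of the regularization.

\begin{lemma}\label{lem:hensel}
Let $\eta>0$, let $n$ be large, and put $r:=\exp(-\eta d^n)$. There is an injective map $y\mapsto y'$ from $\{G_n=t_r,\ |J_n|\ge r^{1/4}\}$ to $\{G_n=0\}$ such that $|y-y'|\le r^{1/2}$ and $|J_n(y')|=|J_n(y)|$.
\end{lemma}

\begin{proof}
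Let $y$ be in the first set. Its orbit stays in $B$ up to time $n$. So $|G_n(y+w)-G_n(y)|\le1$ for $|w|\le M^{-n}$, and the coefficients of degree $i\ge1$ of $w\mapsto G_n(y+w)$ are bounded by $M^{ni}$. Write
\[
G_n(y+w)=t_r+Lw+E(w),\qquad L:=DG_n(y).
\]
On the ball $|w|\le r^{1/2}$, the map $E$ is $M^{2n}r^{1/2}$-Lipschitz. Also $|L^{-1}|\le M^{Nn}r^{-1/4}$. For $n$ large, $M^{2n}r^{1/2}|L^{-1}|<1$ and $r|L^{-1}|\le r^{1/2}$. Hence, for each $t$ with $|t|\le r$, the map $w\mapsto L^{-1}(t-t_r-E(w))$ is a contraction of this ball into itself.

So $G_n$ takes each of the values $0$ and $t_r$ exactly once in the ball of center $y$ and radius $r^{1/2}$. Let $y'$ be the zero. Two balls of the same radius are equal or disjoint, so $y\mapsto y'$ is injective. Finally, $|L^{-1}DG_n(y')-I|<1$ gives $|J_n(y')|=|J_n(y)|$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Fix $\eta>0$, and put
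\[
r:=\exp(-\eta d^n),\qquad\kappa_n:=\nu_{n,r}\{|J_n|<r^{1/4}\}.
\]
The solutions of $G_n=t_r$ with $J_n\neq0$ are simple. So Lemma \ref{lem:hensel} matches a proportion $1-\kappa_n$ of the solutions with distinct zeros of $G_n$. For a test function $\varphi$ and $n$ large, $\varphi$ takes the same value at matched points. With Corollary \ref{cor:test}, we get
\begin{equation}\label{eq:split}
|\langle\nu_n-\mu_n,\varphi\rangle|\le|\langle\nu_n-\nu_{n,r},\varphi\rangle|+|\langle\nu_{n,r}-\mu_n,\varphi\rangle|\le2\kappa_n\sup|\varphi|+\eta\deg\varphi .
\end{equation}
We also have $\nu_n\{|J_n|<r^{1/4}\}\le\kappa_n$. Since $\eta$ is arbitrary, Lemma \ref{lem:cone} shows that it is enough to prove $\kappa_n\to0$.

For this, let $\varepsilon>0$. We will construct polynomials $q_n\in K[y]$ with $\deg q_n\le\varepsilon d^n$ such that, for some constant $C\geq 1$,
\begin{enumerate}
\item[(I)] $|q_n(y)|\le C^n\max\big(|J_n(y)|,|G_n(y)|\big)$ for all $y\in K'^N$ with $F^n(y)\in B$;
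\item[(II)] $\|q_n\|\ge C^{-n}$.
\end{enumerate}
The construction and (I) are in Section \ref{sec:upper}, and (II) is in Section \ref{sec:lower}. Assume them for now.

If $G_n(y)=t_r$, then $F^n(y)\in B$, $|G_n(y)|=r$ and $|J_n(y)|\le M^{Nn}$. So (I) gives
\[
\langle\nu_{n,r},\log|q_n|\rangle\le O(n)-\tfrac14\kappa_n\eta d^n .
\]
On the other hand, (II), \eqref{eq:mu} and \eqref{eq:nu} give
\[
\langle\nu_{n,r},\log|q_n|\rangle\ge-O(n)-(c_0+\eta)\varepsilon d^n .
\]
Therefore $\lim\kappa_n\le4(c_0+\eta)\varepsilon/\eta$. The constant $c_0$ depends only on $F$, and $\varepsilon$ is arbitrary. Hence $\kappa_n\to0$ along $\Uc$. As $\Uc$ is arbitrary, the theorem follows.
\hfill$\square$

\section{Estimates of $|q_n(y)|$}\label{sec:upper}

We cut an orbit of length $n$ into a long piece of length $m:=n-l$ and a short piece of fixed length $l$. In this section and the next, ``fixed'' means independent of $n$.

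\subsection{An auxiliary function on $\overline P\times\overline P$}
Write $z=(y,p)$ and $z'=(x,p')$ for points of the two factors, and $\Ac\otimes\Ac'$ for the coordinate ring of the product. Let $\Ac'_e$ be the $K[x]$-submodule of $\Ac'$ generated by the monomials of degree at most $e$ in $p'$, and let $h(e)$ be its rank. This is the affine Hilbert function of the generic fibre of $\overline P\to\A^N$, so it is a polynomial in $e$ for $e$ large. Hence $h(e)-h(e-N)\le c\,h(e)/e$ for $e$ large, with $c$ depending only on $P$.

Take $e:=\lceil c'd^{lN/(N+1)}\rceil$, with a large constant $c'$ independent of $l$. Then
\begin{equation}\label{eq:count}
h(e)\binom{e+N}{N}+d^{Nl}h(e-N)>d^{Nl}h(e).
\end{equation}
We now fix $l$ so large that $2e<\varepsilon d^l$. Define
\[
\Theta_n(z,z'):=\det\big(p-DF^l(x)\,p'\lambda^m\big).
\]
This is a moderate sequence in a fixed finite-dimensional subspace of $\Ac\otimes\Ac'$. It has degree at most $N$ in $p'$.

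\begin{lemma}\label{lem:aux}
There are moderate sequences $Q_n,R_n,S_{n,1},\dots,S_{n,N}$ in a fixed finite-dimensional subspace of $\Ac\otimes\Ac'$ such that
\begin{equation}\label{eq:identity}
Q_n=R_n\Theta_n+\sum_{i=1}^N\big(F^l(x)_i-y_i\big)S_{n,i},
\end{equation}
the reduction $\bar Q$ is not zero, and $Q_n$ is given by a polynomial of degree at most $e$ in $x$ and at most $e$ in $p'$.
\end{lemma}

\begin{proof}
Let $\mathfrak a\subset\Ac\otimes\Ac'$ be the ideal generated by the $F^l(x)_i-y_i$. View $\Ac'$ as a $K[y]$-algebra through $y=F^l(x)$, and put
\[
\Mc:=K(P)\otimes_{K[y]}\Ac',\qquad\Mc_e:=K(P)\otimes_{K[y]}\Ac'_e .
\]
Then $\Mc$ is the localization of $(\Ac\otimes\Ac')/\mathfrak a$ at the non-zero elements of $\Ac$. Since $K(x)$ has degree $d^{Nl}$ over $K(y)$, the subspace $\Mc_e$ has dimension $d^{Nl}h(e)$ over $K(P)$. Moreover $\Theta_n\Mc_{e-N}\subset\Mc_e$.

Choose $h(e)$ monomials in $p'$ of degree at most $e$ which are independent in $\Ac'$ over $K[x]$. Multiply them by all monomials in $x$ of degree at most $e$. We get $h(e)\binom{e+N}{N}$ elements $X_i\in\Ac'$, linearly independent over $K$. Choose also elements $Y_j\in\Ac'_{e-N}$ whose images form a basis of $\Mc_{e-N}$ over $K(P)$. Consider the equation
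\begin{equation}\label{eq:system}
\sum_i u_iX_i=\Theta_n\sum_jv_jY_j\quad\text{in }\Mc_e,
\end{equation}
with unknowns $u_i,v_j\in K(P)$. By \eqref{eq:count}, it has more unknowns than equations. Write it in a fixed basis of $\Mc_e$ and multiply it by a fixed common denominator. Its coefficients then lie in a fixed finite-dimensional subspace of $\Ac$. By Cramer's rule, it has a non-zero solution with entries in another fixed finite-dimensional subspace of $\Ac$. We scale this solution by an element of $K^*$ so that it has norm $1$, and we put
\[
Q_n:=\sum u_iX_i,\qquad R_n:=\sum v_jY_j .
\]

We claim that $\bar Q\ne0$. Suppose not. Then all $\bar u_i$ vanish, so some $\bar v_j$ does not. Let $\Omega(P)$ be the fraction field of the domain $\Ac\otimes\Omega$. The $Y_j$ remain independent over $\Omega(P)$. So the reduction of \eqref{eq:system} shows that $\bar\Theta$ is a zero divisor in $\Omega(P)\otimes_{K[y]}\Ac'$.

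Extend the scalars to an algebraic closure of $\Omega(P)$, and let $(y,p)$ be the tautological generic point of $P$. The equation $F^l(x)=y$ has $d^{Nl}$ distinct solutions $x$, all generic over $K$. Our ring becomes the product, over these $x$, of the coordinate rings of the closures of the $P_x$. These rings are reduced, because the characteristic is $0$. By Proposition \ref{prop:bundle}, when $p'$ runs through $P_x$, the matrix $p^{-1}DF^l(x)p'$ runs through $H\lambda^l$. Writing it as $h\lambda^l$, we find
\[
\bar\Theta=\det p\cdot\det(I-hg),
\]
where $g$ is the reduction of $\lambda^l\lambda^m=\lambda^n$. By Proposition \ref{prop:nonzero}, this function vanishes identically on no component of $P_x$. So it is not a zero divisor. This contradiction proves the claim.

The elements $Q_n-R_n\Theta_n$ lie in a fixed finite-dimensional space and vanish in $\Mc$. So there is a fixed non-zero $\beta\in\Ac$ with $\beta(Q_n-R_n\Theta_n)\in\mathfrak a$ for all $n$. Replace $Q_n$ and $R_n$ by $\beta Q_n$ and $\beta R_n$. This keeps $\bar Q\neq0$ and the degrees in $x$ and $p'$. On a fixed finite-dimensional subspace of $\mathfrak a$, coefficients with respect to the generators $F^l(x)_i-y_i$ can be chosen by a fixed linear map. This gives the $S_{n,i}$.
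\end{proof}

\subsection{The polynomials $q_n$}\label{sec:qn}
For $T\in\Ac\otimes\Ac'$, define $T^\sharp\in\Ac$ by $T^\sharp(z):=T(z,\Phi^m(z))$. In other words, we substitute
\[
x=F^m(y),\qquad p'=DF^m(y)\,p\,\lambda^{-m}.
\]
By the chain rule, $\Theta_n^\sharp=J_n(y)\det p$. Also, $F^l(x)-y$ becomes $G_n(y)$. So \eqref{eq:identity} gives
\begin{equation}\label{eq:sharp}
Q_n^\sharp=J_n\cdot(R_n^\sharp\det p)+\sum_i(G_n)_i\,S_{n,i}^\sharp\quad\text{in }\Ac .
\end{equation}

Each of $Q_n^\sharp$, $R_n^\sharp\det p$ and $S_{n,i}^\sharp$ is represented by a polynomial $\sum_\gamma T_\gamma(y)p^\gamma$, where the $p^\gamma$ are the monomials of degree at most some fixed $e'$. If $F^n(y)\in B$, then $y$ and $F^m(y)$ are in $B$ and $|DF^m(y)|\le M^m$. Since $\lambda^{-m}$ is moderate, we get
\begin{equation}\label{eq:coeff}
|T_\gamma(y)|\le C^n\quad\text{whenever }F^n(y)\in B .
\end{equation}
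The entries of $F^m$ and $DF^m$ have degree at most $d^m$. So, in the case of $Q_n^\sharp$, we have $\deg T_\gamma\le2e\,d^m+O(1)$.

Let $\Ac_{e'}$ be the $K[y]$-submodule of $\Ac$ generated by these $p^\gamma$. Choose among them a basis $\Psi_1,\dots,\Psi_a$ of $K(y)\otimes_{K[y]}\Ac_{e'}$. There are a fixed non-zero $b\in K[y]$ and fixed $K[y]$-linear maps $\theta_i:\Ac_{e'}\to K[y]$ such that
\begin{equation}\label{eq:theta}
bT=\sum_i\theta_i(T)\Psi_i\quad\text{for }T\in\Ac_{e'} .
\end{equation}
We define $q_n$ to be a polynomial of largest Gauss norm among the $\theta_i(Q_n^\sharp)$.

We have $\theta_i(\sum T_\gamma p^\gamma)=\sum T_\gamma\,\theta_i(p^\gamma)$, and the polynomials $\theta_i(p^\gamma)$ are fixed. Hence
\[
\deg q_n\le2e\,d^{n-l}+O(1)\le\varepsilon d^n
\]
for $n$ large. Applying $\theta_i$ to \eqref{eq:sharp} and using \eqref{eq:coeff}, we obtain (I).

\section{Estimates of $\|q_n\|$}\label{sec:lower}

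We prove (II). The idea is to fix the end point $\Phi^m(z)=\hat\xi$ of the long piece of orbit and to vary its first few steps.

Let $\Tc\subset\Ac$ be a fixed finite-dimensional space with $Q_n\in\Tc\otimes\Ac'$ for all $n$. Put
\[
T_n:=Q_n(\cdot,\hat\xi)\in\Tc\otimes K' .
\]
Since $\hat\xi$ is generic, the $K$-linear map $Q\mapsto Q(\cdot,\hat\xi)$ is injective. All norms on a finite-dimensional space over the complete field $K$ are equivalent. So $T_n$ is moderate, and $\bar Q\neq0$ gives $\bar T\ne0$. Let $j$ and $b_1$ be given by Lemma \ref{lem:dense} for $\Tc$ and the polynomial $b$ of \eqref{eq:theta}.

Every $y\in F^{-m}(\xi)$ is generic and lies in $B$. By Proposition \ref{prop:bundle}, the point
\[
z(y):=\big(y,\ DF^m(y)^{-1}p_0\lambda^m\big)
\]
belongs to $P(K')$, and $\Phi^m(z(y))=\hat\xi$. Therefore $Q_n^\sharp(z(y))=T_n(z(y))$.

The map $F^i$ sends $\mu_m$ to $\mu_{m-i}$. So \eqref{eq:mu} and the chain rule give
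\[
\big\langle\mu_m,\log|b_1\det DF^m|\big\rangle=\langle\mu_m,\log|b_1|\rangle+\sum_{i=1}^{m}\langle\mu_i,\log|\det DF|\rangle\ge-Cn .
\]
Hence there is $y_n\in F^{-m}(\xi)$ with $|b_1(y_n)\det DF^m(y_n)|\ge\exp(-Cn)$. Both factors are moderate, so both are units of $\Oc$. It follows that $z(y_n)=:(y_n,p_n)$ is moderate, and that its reduction $\bar z=(\bar y,\bar p)\in\overline P(\Omega)$ satisfies $b_1(\bar y)\det\bar p\ne0$.

By Lemma \ref{lem:dense}, there is a point $\bar w\in[\bar z]_j$ with $\bar T(\bar w)\ne0$. The solutions of $F^j(y')=F^j(y_n)$ lie in $B$. Since $F^j$ is finite and flat, their reductions are exactly the solutions of $F^j(y')=F^j(\bar y)$ over $\Omega$. So the first component of $\bar w$ is the reduction of a sequence $y_n'\in B(K')$ with $F^j(y'_n)=F^j(y_n)$. By Lemma \ref{lem:dense} again, $b(y_n')$ and $\det DF^j(y_n')$ are units. For $m\ge j$ we have $y_n'\in F^{-m}(\xi)$ and
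\[
z(y_n')=\big(y'_n,\ DF^j(y_n')^{-1}DF^j(y_n)\,p_n\big).
\]
Thus $z(y_n')$ is moderate and reduces to $\bar w$. Consequently, $Q_n^\sharp(z(y'_n))=T_n(z(y_n'))$ is a unit.

Now evaluate \eqref{eq:theta} for $T=Q_n^\sharp$ at $z(y_n')$. The left-hand side is a unit, and the values of the $\Psi_i$ are moderate. So $\max_i|\theta_i(Q_n^\sharp)(y_n')|\ge C^{-n}$ for some $C$. As $y'_n\in B$, we conclude that $\|q_n\|\ge C^{-n}$. This is (II), and the proof of Theorem \ref{thm:main} is complete.

\section{Simple cycles and the role of the field}\label{sec:last}

\begin{proof}[Proof of Corollary \ref{cor:main}]
A fixed point $a$ of $f^n$ is simple when $\det(I-Df^n(a))\ne0$. By Theorem \ref{thm:main}, the simple fixed points have $\nu_n^f$-mass $1-o(1)$. Those whose exact period is less than $n$ are fixed by $f^j$ for some $j\le n/2$, so there are $O(d^{kn/2})$ of them. Removing a mass $o(1)$ does not change the limit of $\nu_n^f$.
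\end{proof}

\begin{remark}\label{rem:charp}\rm
In characteristic $p>0$, the theorem fails for a well-known example. Let $f(z)=z+z^p$ and $n=p^j$. Then $f^n(z)=z+z^{p^n}$, so the origin carries all but one of the $p^n+1$ fixed points of $f^n$. But $f$ has good reduction, and $\mu_f$ is the Dirac mass at the Gauss point. Here the derivative cocycle is trivial, so the analogue of Proposition \ref{prop:nonzero} is false.
\end{remark}

\begin{remark}\label{rem:height}\rm
Let $t\in\Z_p$ be a transcendental number for which there are integers $a_j\neq0$ and $m_j\to\infty$ with $|t-a_j|\le p^{-m_j}$ and $\log|a_j|_\infty=o(m_j)$. The roots of $z^{m_j}=t-a_j$ form a Galois orbit over $\Q(t)$, and their heights tend to $0$. They all lie in the disc $|z|\le1/p$ of $\C_p$, so they do not equidistribute towards the Gauss point, which supports the canonical measure of $z\mapsto z^2$. Thus, over an arbitrary field $K$, a proof of Theorem \ref{thm:main} has to use more about periodic points than the smallness of their heights.
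\end{remark}

\end{document}
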